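\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{notation}{Notation}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
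\newcommand{\vac}{\mathbf{1}}
\newcommand{\QQ}{\mathbb{Q}}

\begin{document}

\title{Duflo isomorphism for symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Duflo's conjecture for symmetric spaces: on an arbitrary symmetric space $G/K$, the algebra of invariant differential operators on half-densities is isomorphic to the algebra $S(\fp)^K$ of invariant polynomials. The proof rests on a non-archimedean estimate for the Harish-Chandra isomorphism which is uniform with respect to twisting by a $2$-cocycle.
\end{abstract}

\maketitle

\section{Introduction}
In this paper we extend the isomorphisms of Harish-Chandra and of Duflo to arbitrary symmetric spaces. The isomorphism is defined by the orbit method, which a priori produces rational functions. We show that these functions have no poles by estimating them over valued fields.

Let us begin with the case of real Lie groups. Suppose that $\sigma$ is an involution of a Lie group $G$ and that $K$ is an open subgroup of the group of its fixed points. No assumption is made on the structure of $G$. Let $\fg=\fk\oplus\fp$ be the decomposition of the Lie algebra into eigenspaces of $\sigma$. We denote by $\mathbb{D}(G/K)$ the algebra of $G$-invariant differential operators on half-densities on $G/K$. If $G/K$ carries an invariant measure, this is the algebra of invariant differential operators on functions. Its associated graded algebra is $S(\fp)^K$.

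The algebra $\mathbb{D}(G/K)$ is commutative. This was proved by A.~Lichnerowicz \cite{L} in the presence of an invariant measure and by M.~Duflo \cite{D2} in general. Duflo's conjecture \cite{D3}, in the case of symmetric spaces, predicts that $\mathbb{D}(G/K)$ is isomorphic to $S(\fp)^K$. We prove it.

\begin{thm}\label{thm:1}
For every symmetric space $G/K$ there is a canonical isomorphism of filtered algebras
\[
\gamma\colon \mathbb{D}(G/K)\to S(\fp)^K
\]
which induces the identity map of the associated graded algebras.
\end{thm}

For reductive $G$ this is the theorem of Harish-Chandra (see \cite{He}), and for a Lie group regarded as a symmetric space the existence of such an isomorphism is the theorem of Duflo \cite{D1}. The nilpotent and the solvable cases are due to Y.~Benoist \cite{Be} and F.~Rouvi\`ere \cite{R1}. The case where $\fg$ has an invariant scalar product which changes sign under $\sigma$ is due to A.~Alekseev and E.~Meinrenken \cite{AM}.

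The closest earlier result is that of C.~Torossian \cite{T}. He used the orbit method to embed the algebra of invariant operators into the field of invariant rational functions on $\fp^*$, and conjectured that the image consists of polynomials. The problem was subsequently studied by the Kashiwara--Vergne method (see \cite{R2}) and, by A.~Cattaneo and Torossian \cite{CT}, with the help of Kontsevich's diagrams. To our knowledge the general case has remained open.

Our argument bears some resemblance to the treatment of gerbes by P.~Bressler, A.~Gorokhovsky, R.~Nest and B.~Tsygan \cite{BGNT}. They pass to jets, so that functions on the base become scalars and the gerbe becomes a closed $2$-form. Their comparison of the quantum and the classical complexes commutes with the action of this form, and therefore it can be twisted.

We work in an elementary setting, with the symmetrization map $\beta$ as the comparison map. We expand polynomials at a variable point $f\in\fp^*$ and treat functions of $f$ as scalars. The point $f$ then enters only through the closed $2$-form
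\[
B_f(x,y)=f([x,y])
\]
on the Lie algebra, and $\beta$ commutes with the twist by $B_f$. Over a field this twist can be undone. Over a valuation ring in general it cannot, and it is over valuation rings that poles are detected. So we need a bound which holds for all twists at once.

Suppose that the ground field is algebraically closed and carries a non-archimedean absolute value which is trivial on $\QQ$. A $\sigma$-stable lattice $\Lambda\subset\fg$ and a point $f\in\fp^*$ determine a polydisc in $\fp^*$ with center $f$, hence a Gauss norm $\|\cdot\|_{f,\Lambda}$ on polynomials. The principal technical result (Theorem \ref{thm:estimate}) takes the following form.

\begin{thm}\label{thm:2}
If $\Lambda$ is closed under the bracket, then
\[
\|\gamma(\beta(P))\|_{f,\Lambda}\le\|P\|_{f,\Lambda}
\]
for every $f\in\fp^*$ and every $P\in S(\fp)^{\fk}$.
\end{thm}

The heart of the matter is the semisimple case. There $\gamma$ is the Harish-Chandra isomorphism, but $\Lambda$ need not be related to any root decomposition. The estimate comes from the observation that the derivative of an invariant polynomial $Q$ along a root is an eigenvalue of $\ad(dQ)$, and that an operator which preserves a lattice has integral eigenvalues.

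The general case is reduced to the semisimple one along abelian and Heisenberg ideals. Over a field this is the familiar induction of Mackey and Duflo, which also underlies \cite{T}. What we add is control of the norms at each step. We give this induction in full, so the only facts about invariant operators which we assume concern semisimple Lie algebras.

The induction forces us to allow central extensions from the start. We therefore work with \emph{twisted pairs}, that is, with symmetric pairs equipped with a $2$-cocycle which changes sign under $\sigma$. A twisted pair has an algebra $D$ of invariant operators and an affine space $X$ which replaces $\fp^*$ (see \ref{ss:pairs}). In this generality the main theorem (Theorem \ref{thm:main}) reads as follows.

\begin{thm}\label{thm:3}
For every twisted pair over a field $F$ of characteristic zero there is a canonical isomorphism of algebras $\gamma\colon D\to F[X]^{\fk}$.
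\end{thm}

Section \ref{s:pairs} introduces twisted pairs and recalls the theorem of Harish-Chandra. Section \ref{s:val} deals with lattices and shows how to make a twist integral without increasing the norms of invariant polynomials. In Section \ref{s:HC} we prove the estimate in the semisimple case, and in Section \ref{s:red} we show that it is compatible with reduction along an ideal. The main results are deduced in Section \ref{s:main}.

\section{Symmetric pairs}\label{s:pairs}
All fields have characteristic zero and all Lie algebras are finite dimensional.

\subsection{Twisted pairs}\label{ss:pairs}

\begin{definition}
A \emph{twisted pair} over a field $F$ is a Lie algebra $\fg$ over $F$ together with an automorphism $\sigma$ such that $\sigma^2=1$ and a non-zero central element $z$ such that $\sigma z=-z$.
\end{definition}

An ordinary symmetric pair $(\fg_0,\sigma)$ is regarded as the twisted pair $\fg_0\oplus Fz$.

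\begin{notation}
For a $\sigma$-stable subspace or lattice $L$ we write $L_\pm$ for its $\pm1$-eigenspaces. We put $\fk=\fg_+$ and $\fp=\fg_-$. A bar denotes the quotient by $Fz$, as in $\bar\fg=\fg/Fz$. Let
\[
X=\{f\in\fp^*\mid f(z)=1\},\qquad F[X]=S(\fp)/(z-1).
\]
Elements of $\fp^*$ are extended by zero on $\fk$.
\end{notation}

Let $\delta$ be the character $\delta(k)=\frac12\tr(\ad k|_{\fp})$ of $\fk$. We set
\[
U=U(\fg)/(z-1),\qquad M=U\otimes_{U(\fk)}F_\delta,\qquad D=\End_U(M),
\]
and denote by $\vac$ the generator of $M$. The map $u\mapsto u(\vac)$ identifies $D$ with the space of all $m\in M$ such that $km=\delta(k)m$ for $k\in\fk$. We make this identification throughout.

The symmetrization map $S(\fp)\to U(\fg)$ is $F[z]$-linear. By the Poincar\'e--Birkhoff--Witt (PBW) theorem it induces a linear isomorphism $\beta\colon F[X]\to M$. For $k\in\fk$ we have
\[
k\,\beta(P)=\beta(\ad k\,(P))+\delta(k)\beta(P).
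\]
Hence $\beta$ restricts to a linear isomorphism $F[X]^{\fk}\to D$. Let $M_{\le m}$ be the image of the polynomials of degree at most $m$. It is stable under $\fk$.

\subsection{Symmetrization with a twist}\label{ss:twist}
Let $f\in X$. For $x\in\bar\fg$ we denote by $x_f$ the unique lift of $x$ to $\ker f\subset\fg$. Then
\begin{equation}\label{eq:twist}
[x_f,y_f]=[x,y]_f+B_f(x,y)z,\qquad B_f(x,y):=f([x_f,y_f]).
\end{equation}
The form $B_f$ is a $2$-cocycle on $\bar\fg$. It vanishes on $\fk\times\fk$ and on $\bar\fp\times\bar\fp$.

If $(y_j)$ is a basis of $\bar\fp$, then the $y_{j,f}$ are affine coordinates on $X$ centered at $f$. In these coordinates $\beta$ is given by the same formula for every $f$:
\begin{equation}\label{eq:sym}
\beta(y_{j_1,f}\cdots y_{j_m,f})=\frac1{m!}\sum_{\tau\in S_m}y_{j_{\tau(1)},f}\cdots y_{j_{\tau(m)},f}\,\vac .
\end{equation}
Thus $f$ affects the relation between $F[X]$ and $M$ only through the twist in \eqref{eq:twist}.

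\subsection{The Harish-Chandra isomorphism}\label{ss:HC}
Suppose that $\bar\fg$ is semisimple. Then $\fg=Fz\oplus\fs$ with $\fs=[\fg,\fg]\cong\bar\fg$. We have $X=\fs_-^*$ and $\delta=0$.

Assume first that $F$ is algebraically closed. Let $K$ be the connected subgroup of the adjoint group of $\fs$ with Lie algebra $\fk$, and let $\fa\subset\fs_-$ be a Cartan subspace. Choose a system of positive restricted roots. Let $\fn$ be the sum of the positive root spaces $\fs_\alpha$, let $\rho=\frac12\sum_{\alpha>0}(\dim\fs_\alpha)\alpha$, and let $W$ be the restricted Weyl group. Then $\fs=\fn\oplus\fa\oplus\fk$. We embed $\fa^*$ into $X$ by means of the Killing form. For $m\in M$ let $\pr(m)\in S(\fa)=F[\fa^*]$ be defined by $m\in\pr(m)\vac+\fn M$.

\begin{thm}[Chevalley, Harish-Chandra]\label{thm:HC}
\leavevmode
\begin{enumerate}
\item The set $K\fa^*$ is dense in $X$, and the restriction map $F[X]^{\fk}\to F[\fa^*]^W$ is an isomorphism.
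\item The map which sends $u\in D$ to the function $\lambda\mapsto\pr(u)(\lambda+\rho)$ is an isomorphism of algebras $D\to F[\fa^*]^W$.
\end{enumerate}
\end{thm}

See \cite[Ch.~II, \S5]{He}, \cite{KR} and \cite[Ch.~9]{Di}. The pair $(\fs,\sigma)$ is defined over $\overline{\QQ}$, so these statements do not depend on the algebraically closed field $F$.

We denote by $\gamma\colon D\to F[X]^{\fk}$ the resulting isomorphism. It does not depend on $(\fa,\fn)$, because all such pairs are conjugate under $K$. By Galois descent $\gamma$ is therefore defined over an arbitrary field $F$. It commutes with isomorphisms of twisted pairs and with extension of scalars.

\section{Calculus in the presence of a valuation}\label{s:val}
By a \emph{valued field} we mean an algebraically closed field $E$ with a real valued non-archimedean absolute value which is trivial on $\QQ$. Its ring of integers is denoted by $V$. Note that $\overline{\QQ}\subset V$.

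\subsection{Lattices}
A \emph{lattice} in a finite dimensional $E$-vector space is the $V$-span of a basis. Finitely generated torsion free $V$-modules are free. Hence the image of a lattice in a quotient space is a lattice, and its intersection with a subspace is a lattice and a direct summand. A bilinear pairing between two lattices has a diagonal matrix in suitable bases, as one sees by Gaussian elimination with pivots of maximal absolute value.

Let $\fg$ be a twisted pair over $E$. A \emph{Lie lattice} is a $\sigma$-stable lattice $\Lambda\subset\bar\fg$ such that $[\Lambda,\Lambda]\subset\Lambda$. We stress that it lies in $\bar\fg$, so that no condition is imposed on the twist.

Let $f\in X$ and let $(y_j)$ be a basis of $\Lambda_-$. We define $\|P\|_{f,\Lambda}$ to be the largest absolute value of a coefficient of $P\in E[X]$, written as a polynomial in the $y_{j,f}$. This Gauss norm is multiplicative and independent of the basis. It satisfies $|P(f)|\le\|P\|_{f,\Lambda}$. It is not increased by the partial derivatives with respect to the $y_{j,f}$, nor by enlarging $\Lambda$. It does not change if $f$ is replaced by a point $f_1$ with $(f_1-f)(\Lambda_-)\subset V$.

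\subsection{Integral twists}
We say that $(f,\Lambda)$ is \emph{integral} if $\Lambda$ is a Lie lattice and $B_f(\Lambda,\Lambda)\subset V$. By \eqref{eq:twist},
\[
\Lambda_f:=Vz\oplus\{x_f\mid x\in\Lambda\}
\]
is then a Lie algebra over $V$. Let $M_{f,\Lambda}\subset M$ be the $U(\Lambda_f)$-submodule generated by $\vac$.

\begin{lemma}\label{lem:PBW}
Suppose that $(f,\Lambda)$ is integral and that $(y_j)$ is a basis of $\Lambda_-$. Then the ordered monomials in the $y_{j,f}$, applied to $\vac$, form a $V$-basis of $M_{f,\Lambda}$. Moreover, $\beta(P)\in M_{f,\Lambda}$ if and only if $\|P\|_{f,\Lambda}\le1$.
\end{lemma}
\begin{proof}
Elements of $\Lambda_+$ preserve $\Lambda_-$, so $\delta(\Lambda_+)\subset V$. The first claim now follows from the PBW theorem. By \eqref{eq:sym} and the inclusion $\QQ\subset V$, the map $\beta$ sends a monomial to the corresponding basis vector plus a $V$-linear combination of basis vectors of lower degree. This gives the second claim.
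\end{proof}

\subsection{Balancing}\label{ss:bal}
Let $\Lambda$ be a Lie lattice and let $f\in X$ be arbitrary. Choose bases $(k_i)$ of $\Lambda_+$ and $(y_j)$ of $\Lambda_-$ such that $B_f(k_i,y_j)=0$ for $i\ne j$. Call an index $i$ \emph{large} if it occurs in both bases and $b_i:=B_f(k_i,y_i)$ satisfies $|b_i|\ge1$. Let $\Lambda^\flat$ be the lattice obtained by replacing $k_i$ and $y_i$ with $b_i^{-1/2}k_i$ and $b_i^{-1/2}y_i$ for all large $i$. Rescalings of this kind are familiar from the orbit method for $p$-adic groups, cf.~\cite{Ho}.

\begin{lemma}\label{lem:bal}
\leavevmode
\begin{enumerate}
\item The pair $(f,\Lambda^\flat)$ is integral.
\item Let $P\in E[X]^{\fk}$, and let $P_0$ be obtained from $P$ by setting $y_{i,f}=0$ for all large $i$. Then
\[
\|P\|_{f,\Lambda^\flat}=\|P_0\|_{f,\Lambda}\le\|P\|_{f,\Lambda}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It is clear that $B_f(\Lambda^\flat,\Lambda^\flat)\subset V$. Let $(e_a)$ be the union of the two bases of $\Lambda$, and write $[e_a,e_b]=\sum_c s_{ab}^ce_c$ with $s_{ab}^c\in V$. Put $m_a=|b_i|$ if $e_a$ is $k_i$ or $y_i$ with $i$ large, and $m_a=1$ otherwise. Then $|B_f(x,e_a)|\le m_a$ for all $x\in\Lambda$. We claim that
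\[
|s_{ab}^c|\,m_c\le\max(m_a,m_b).
\]
This is obvious if $m_c=1$. Otherwise let $e_{c'}$ be the basis vector paired with $e_c$. The left hand side equals $|B_f([e_a,e_b],e_{c'})|$, and the claim follows from the cocycle identity
\[
B_f([e_a,e_b],e_{c'})=-B_f([e_b,e_{c'}],e_a)-B_f([e_{c'},e_a],e_b).
\]
Consequently $|s_{ab}^c|^2m_c\le m_am_b$. This says precisely that the structure constants in the rescaled basis lie in $V$.

(2) Denote the rescaled bases again by $(k_i)$ and $(y_j)$. The variables of $P_0$ were not rescaled, so
\[
\|P_0\|_{f,\Lambda}=\|P_0\|_{f,\Lambda^\flat}\le\|P\|_{f,\Lambda^\flat}.
\]
Suppose that the inequality is strict. Normalize $P$ so that $\|P\|_{f,\Lambda^\flat}=1$, and reduce it modulo the maximal ideal of $V$. We obtain a non-zero polynomial, every monomial of which contains a variable with large index. Let $R$ be its non-zero homogeneous component of lowest degree.

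For large $i$, the derivation $\ad k_i$ annihilates $P$. By (1) and \eqref{eq:twist} it is the sum of $\partial/\partial y_{i,f}$ and a linear vector field with coefficients in $V$. Hence $\partial R/\partial y_{i,f}=0$ for all large $i$. The residue field has characteristic zero, so $R$ contains no variable with large index. This is a contradiction.
\end{proof}

\subsection{Derivations}
The following fact is known in the theory of valued differential fields, cf.~\cite[Ch.~6]{ADH}. We include a proof of the version we need.

\begin{lemma}\label{lem:der}
Let $L$ be a field with a non-archimedean absolute value which is trivial on $\QQ$. Let $L_0\subset L$ be a subfield such that $[L:L_0]<\infty$ and $|L_0^\times|=|L^\times|$. If a derivation $\partial$ of $L$ satisfies $|\partial a|\le|a|$ for all $a\in L_0$, then it does so for all $a\in L$.
\end{lemma}
\begin{proof}
The restriction of $\partial$ to $L_0$ extends by continuity to a derivation $\widehat L_0\to\widehat L$ between the completions. It extends further, in a unique way, to the finite extension $\widehat L$ of $\widehat L_0$. The result agrees with $\partial$ on $L$, because $L/L_0$ is algebraic. We may therefore assume that both fields are complete.

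Let $L_1$ be maximal among the intermediate fields on which the inequality holds, and suppose that $L_1\ne L$. Choose $a\in L$ with $\Tr_{L/L_1}a=0$ and $|a|=1$. There is no $c\in L_1$ with $|a-c|<1$, for otherwise
\[
1=|[L:L_1]\,c|=|\Tr_{L/L_1}(c-a)|\le|a-c|<1.
\]
Thus the residue class of $a$ has degree $m>1$ over the residue field of $L_1$. Lift its minimal polynomial to a monic polynomial $g$ over the ring of integers of $L_1$. By Hensel's lemma $g$ has a root $b\in L$ with the same residue class as $a$, and $|g'(b)|=1$. Applying $\partial$ to the equation $g(b)=0$ we find that $|\partial b|\le1$. Since $|\sum_{i<m}c_ib^i|=\max|c_i|$ for $c_i\in L_1$, the inequality holds on $L_1(b)$. This contradicts the maximality of $L_1$.
\end{proof}

\section{The Harish-Chandra isomorphism with a twist}\label{s:HC}
In this section $\fg=Ez\oplus\fs$ is a twisted pair over a valued field $E$, with $\fs$ semisimple. We keep the notation of \ref{ss:HC}. We fix a $\sigma$-stable $\overline{\QQ}$-form of $\fs$ and take $\fa$ to be defined over $\overline{\QQ}$.

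\begin{prop}\label{prop:ss}
For every Lie lattice $\Lambda$, every $f\in X$ and every $P\in E[X]^{\fk}$,
\[
\|\gamma(\beta(P))\|_{f,\Lambda}\le\|P\|_{f,\Lambda}.
\]
\end{prop}

We first pass to the generic point of the polydisc, and then replace $\Lambda$ by a lattice adapted to the roots.

\subsection{The generic point}
Extend the norm $\|\cdot\|_{f,\Lambda}$ to an absolute value on an algebraic closure $E'$ of $E(X)$, and let $V'$ be the ring of integers of $E'$. The group $|E^\times|$ is divisible, so $|E'^\times|=|E^\times|$. Let $\phi\in X(E')$ be the tautological point.

By Theorem \ref{thm:HC}(1), $\phi$ is conjugate under $K(E')$ to a point $\lambda\in\fa^*\otimes E'$. Thus
\begin{equation}\label{eq:gauss}
|Q(\lambda)|=|Q(\phi)|=\|Q\|_{f,\Lambda}\qquad\text{for }Q\in E[X]^{\fk}.
\end{equation}
In particular, evaluation at $\lambda$ is injective on $E[\fa^*]^W$. It is then injective on $E[\fa^*]$, which is integral over $E[\fa^*]^W$. So $\lambda$ is regular, and it defines an embedding of $L:=E(\fa^*)$ into $E'$.

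For a root $\alpha$, let $\partial_\alpha$ denote the derivative on $\fa^*$ in the direction $\alpha$.

\begin{lemma}\label{lem:root}
For every root $\alpha$ and every $Q\in E[\fa^*]$,
\[
|(\partial_\alpha Q)(\lambda)|\le|Q(\lambda)|.
\]
In particular $|(\lambda,\alpha)|\ge1$, where $(\ ,\ )$ is the form induced by the Killing form.
\end{lemma}
\begin{proof}
Suppose first that $Q\in E[X]^{\fk}$, and let $(y_j)$ be a basis of $\Lambda_-$. The coefficients of
\[
dQ(\phi)=\sum_j\frac{\partial Q}{\partial y_{j,f}}(\phi)\,y_j\in\fs_-\otimes E'
\]
have absolute value at most $\|Q\|_{f,\Lambda}$. Each operator $\ad y_j$ preserves $\Lambda$. Hence all eigenvalues of $\ad dQ(\phi)$ have absolute value at most $\|Q\|_{f,\Lambda}$.

By invariance, $dQ(\phi)$ is conjugate to $dQ(\lambda)$, and $\lambda([\fk,dQ(\lambda)])=0$. Since $\lambda$ is regular, the last equation implies that $dQ(\lambda)\in\fa\otimes E'$. The eigenvalue of $\ad dQ(\lambda)$ on $\fs_\alpha$ is $\alpha(dQ(\lambda))=(\partial_\alpha Q)(\lambda)$. Together with \eqref{eq:gauss} this proves the inequality for $Q\in E[\fa^*]^W$.

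The inequality passes to quotients, so it holds on $L^W$. By Lemma \ref{lem:der} it holds on $L$. For the last claim take $Q=(\,\cdot\,,\alpha)$. Then $\partial_\alpha Q=(\alpha,\alpha)$ is a non-zero rational number.
\end{proof}

\subsection{The adapted lattice}

\begin{proof}[Proof of Proposition \ref{prop:ss}]
We may assume that $\|P\|_{f,\Lambda}=1$. Let $\Lambda_0\subset\fs\otimes E'$ be the $V'$-span of the $\overline{\QQ}$-form of $\fs$. It is a Lie lattice. We describe a basis of it in which $B_\lambda$ is diagonal.

Let $\kappa$ be the Killing form. For $\alpha>0$, the form $\kappa(x,\sigma y)$ on $\fs_\alpha$ is symmetric and non-degenerate. Choose an orthonormal basis $(x_{\alpha,i})$ for it over $\overline{\QQ}$, and put
\[
k_{\alpha,i}=x_{\alpha,i}+\sigma x_{\alpha,i},\qquad y_{\alpha,i}=x_{\alpha,i}-\sigma x_{\alpha,i}.
\]
Let $H_1,\dots,H_l$ be the basis of $\fa$ dual to the simple roots $\alpha_1,\dots,\alpha_l$. Together with a $\overline{\QQ}$-basis of the centralizer $\fm$ of $\fa$ in $\fk$, these vectors form a basis of $\Lambda_0$. The subspaces $\fm$ and $\fa$ lie in the kernel of $B_\lambda$. The only non-zero pairings between the remaining basis vectors of $\fk$ and of $\fs_-$ are
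\[
B_\lambda(k_{\alpha,i},y_{\alpha,i})=(\lambda,\alpha)\,\kappa(y_{\alpha,i},y_{\alpha,i})=-2(\lambda,\alpha).
\]
By Lemma \ref{lem:root}, all indices $(\alpha,i)$ are large.

Apply Lemma \ref{lem:bal} to $\Lambda_0$ and $\lambda$. The polynomial $P_0$ is $P(\lambda+\sum t_i\alpha_i)$, written in the coordinates $t_i=H_{i,\lambda}=H_i-\lambda(H_i)$. Its coefficients are rational multiples of the values at $\lambda$ of iterated derivatives of $P|_{\fa^*}$ along roots. By Lemma \ref{lem:root} and \eqref{eq:gauss} they lie in $V'$. Therefore $\|P\|_{\lambda,\Lambda_0^\flat}\le1$, and Lemma \ref{lem:PBW} gives $\beta(P)\in M_{\lambda,\Lambda_0^\flat}$.

The vectors $k_{\alpha,i}$ and $y_{\alpha,i}$ were rescaled by the same factor. Hence $\Lambda_0^\flat$ is the direct sum of its intersections with $\fn$, $\fa$ and $\fk$. Moreover, $\lambda$ vanishes on $\fn$ and on $\fk$. The PBW theorem over $V'$, with the factors taken in the order $\fn$, $\fa$, $\fk$, shows that
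\[
\pr(\beta(P))\in V'[t_1,\dots,t_l].
\]
At the point $\lambda+\rho$ the coordinates $t_i$ take the rational values $\rho(H_i)$. Thus $|\gamma(\beta(P))(\lambda)|\le1$. It remains to apply \eqref{eq:gauss} to the invariant polynomial $\gamma(\beta(P))$.
\end{proof}

\section{Reduction along an ideal}\label{s:red}

\subsection{The reduced pair}\label{ss:red}
Let $\fg$ be a twisted pair over a field $F$ such that $\bar\fg$ is not semisimple. Let $\fc\subset\fg$ be the preimage of the last non-zero term of the derived series of the radical of $\bar\fg$. Then $[\fc,\fc]\subset Fz$. We define an ideal $\fe$ as follows.
\begin{itemize}
\item \emph{The abelian case.} If the center of $\fc$ is larger than $Fz$, let $\fe$ be this center.
\item \emph{The Heisenberg case.} Otherwise let $\fe=\fc$.
\end{itemize}
In both cases $\fe$ is a $\sigma$-stable nilpotent ideal which strictly contains $Fz$. In particular $\delta$ vanishes on $\fe_+$.

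For the rest of this section we extend scalars to $\widetilde F=F(X)$, and $f\in X(\widetilde F)$ is the tautological point. Put
\[
\fe^0=\fe\cap\ker f,\qquad \fh=\{x\in\fg\mid f([x,\fe])=0\}.
\]
Then $\fe^0=\fe_+\oplus\fe^0_-$, the subspace $\fh$ is a $\sigma$-stable subalgebra, and $[\fh,\fe]\subset\fe^0$.

The \emph{reduced pair} is $\fg'=\fh/\fe^0$ in the abelian case and $\fg'=\fh$ in the Heisenberg case. It is a twisted pair over $\widetilde F$, and $\dim\fg'<\dim\fg$. Objects attached to it are marked with a prime. The form $f$ induces a point $f'\in X'$.

\begin{prop}\label{prop:red}
There is a homomorphism of $\widetilde F$-algebras $r\colon D\to D'$, compatible with isomorphisms and with extension of scalars, which has the following property. For every valued field $E\supset\widetilde F$ and every Lie lattice $\Lambda\subset\bar\fg\otimes E$ there is a Lie lattice $\Lambda'\subset\bar\fg'\otimes E$ such that
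\begin{equation}\label{eq:red}
\|\beta'^{-1}(r(\beta(P)))\|_{f',\Lambda'}\le\|P\|_{f,\Lambda}\qquad\text{for all }P\in E[X]^{\fk}.
\end{equation}
\end{prop}

The two cases are treated in \ref{ss:ab} and \ref{ss:heis}. In both of them the compatibilities are evident from the construction.

\subsection{The abelian case}\label{ss:ab}
We write $\tr_L$ for the trace of the adjoint action on a subquotient $L$ of $\fg$. Let
\[
\fb=\{a\in\fe\mid f([\fg,a])=0\}.
\]
It is stable under $\sigma$ and under $\fh$. Hence $\theta=\frac12(\tr_{\fe}+\tr_{\fb})$ is a character of $\fh$. It vanishes on $\fe$. It also vanishes on $\fh_-$, whose elements interchange the eigenspaces of $\sigma$.

\begin{lemma}\label{lem:char}
On $\fh_+$ we have $\delta+\tr_{\fe_+}=\delta'+\theta$.
\end{lemma}
\begin{proof}
We first show that $[\fh_+,\fb_-]=0$, by the argument of Duflo and Vergne \cite{DV}. The pairing $\fk\times\fe_-\to\widetilde F$ given by $f([k,a])$ has left kernel $\fh_+$ and right kernel $\fb_-$. Let $k\in\fh_+$ and $a\in\fb_-$. Suppose that $\eta([k,a])\ne0$ for some $\eta\in\fp^*$ with $\eta(z)=0$. Bordering a maximal non-zero minor by $k$ and $a$, we see that the pairing defined by $f+t\eta$ has larger rank over $\widetilde F(t)$. This is impossible, because $f$ is the generic point of $X$. Thus $[k,a]$ is annihilated by all such $\eta$. It is also annihilated by $f$, so it is zero.

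It follows that $\tr_{\fb}=\tr_{\fb_+}$ on $\fh_+$. Next, $f([\ ,\ ])$ is a perfect $\fh_+$-invariant pairing between $\fp/\fh_-$ and $\fe_+/\fb_+$. Therefore, on $\fh_+$,
\[
2\delta=\tr_{\fp/\fh_-}+\tr_{\fh_-/\fe_-}+\tr_{\fe_-}
=-\tr_{\fe_+}+\tr_{\fb}+2\delta'+\tr_{\fe_-},
\]
which is the claim.
\end{proof}

Let $d=\dim\fe_+$ and let $\omega$ be a generator of $\bigwedge^d\fe_+$. Consider the Lie algebra homology
\[
T=H_d(\fe^0,M),
\]
computed by the Koszul complex $\bigwedge^\bullet\fe^0\otimes M$. The algebra $\fh$ acts diagonally on this complex, and its ideal $\fe^0$ acts trivially on homology. We twist this action by the character $-\theta$. In this way $T$ becomes a $U'$-module, on which $D$ acts by endomorphisms.

The element $\omega\otimes\vac$ is a cycle. By Lemma \ref{lem:char}, $\fk'$ acts on its class by the character $\delta'$. So there is a morphism of $U'$-modules $\iota\colon M'\to T$ which sends $\vac'$ to this class.

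\begin{lemma}\label{lem:iota}
The map $\iota$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $N=M/\fe^0_-M$. By the PBW theorem $M$ is free over $S(\fe^0_-)$. Hence the projection $\bigwedge^\bullet\fe^0\otimes M\to\bigwedge^\bullet\fe_+\otimes N$ is a quasi-isomorphism. It identifies $T$ with the space $N^{\fe_+}$ of invariants. Explicitly, one takes the coefficient of $\omega$ in a cycle and reduces it modulo $\fe^0_-M$.

Filter $N$ by the images of the $M_{\le m}$, so that $\gr N=S(\fp/\fe_-)$. For $c\in\fe_+$ and $y_1,\dots,y_m\in\fp$ we have
\[
c\,y_1\cdots y_m\vac=\sum_i y_1\cdots[c,y_i]\cdots y_m\vac
\equiv\sum_i[c,y_i]\,y_1\cdots\widehat{y_i}\cdots y_m\vac \mod M_{\le m-2},
\]
because the commutators $[y_j,[c,y_i]]$ lie in $\fk$. The element $[c,y_i]$ is congruent to $f([c,y_i])z$ modulo $\fe_-^0$. Thus $c$ lowers the filtration of $N$ by one, and acts on $\gr N$ as the derivation $y\mapsto f([c,y])$. The common kernel of these derivations is $S(\fh_-/\fe_-)$. Hence
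\[
\gr(N^{\fe_+})\subset S(\fh_-/\fe_-)=\gr M'.
\]

On the other hand, for $x_1,\dots,x_m\in\fh_-$ the Leibniz rule gives
\begin{equation}\label{eq:leibniz}
x_1\cdots x_m(\omega\otimes\vac)=\omega\otimes x_1\cdots x_m\vac+\sum_{I\ne\emptyset}\bigl((\ad x)_I\,\omega\bigr)\otimes x_{I^c}\vac .
\end{equation}
Here $I$ runs over subsets of $\{1,\dots,m\}$, and the subscripts denote ordered products. The terms of the sum lie in $\bigwedge^d\fe^0\otimes M_{\le m-1}$. So $\iota\colon M'\to N$ is filtered, and $\gr\iota$ is the inclusion of $S(\fh_-/\fe_-)$ into $S(\fp/\fe_-)$. It follows that $\iota$ maps $M'$ bijectively onto $N^{\fe_+}$.
\end{proof}

We define $r$ by transporting the action of $D$ on $T$ to $M'$. Thus, for $u\in D\subset M$, the element $r(u)\in M'$ is determined by the condition that $\iota(r(u))$ is the image of $u$ in $N$.

\begin{proof}[Proof of \eqref{eq:red} in the abelian case]
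By Lemma \ref{lem:bal} we may replace $\Lambda$ by $\Lambda^\flat$, and so assume that $(f,\Lambda)$ is integral. Let $\Lambda'$ be the image of $\Lambda\cap\bar\fh$ in $\bar\fg'=\fh/\fe$. Then $(f',\Lambda')$ is integral as well. We may assume that $\|P\|_{f,\Lambda}=1$, so that $u=\beta(P)$ lies in $M_{f,\Lambda}$.

Choose a basis of $\Lambda\cap\bar\fe_-$, extend it to a basis of $\Lambda\cap\bar\fh_-$, and then to a basis of $\Lambda_-$. Lift these vectors to $\ker f$, keeping this order. Let $N_V$ be the image of $M_{f,\Lambda}$ in $N$. By Lemma \ref{lem:PBW}, the ordered monomials which contain no vector of the first group form a $V$-basis of $N_V$. Those which contain only vectors of the second group form a $V$-basis of $M'_{f',\Lambda'}$.

Take $\omega$ to be a generator of $\bigwedge^d(\Lambda_f\cap\fe_+)$. Elements of $\Lambda_f\cap\fh$ preserve the lattice $\Lambda_f\cap\fe^0$. So \eqref{eq:leibniz} shows that $\iota$ sends each basis monomial of $M'_{f',\Lambda'}$ to the same monomial in $N_V$ plus an element of $N_V$ of lower degree. By induction on the degree, $\iota^{-1}(N_V)=M'_{f',\Lambda'}$. Hence $r(u)\in M'_{f',\Lambda'}$, and \eqref{eq:red} follows from Lemma \ref{lem:PBW}.
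\end{proof}

\subsection{The Heisenberg case}\label{ss:heis}
Now $f([\ ,\ ])$ is a symplectic form on $\fe^0$, the subspaces $\fe_+$ and $\fe^0_-$ are Lagrangian, and $\fg=\fh\oplus\fe^0$. Let $A\subset U$ be the Weyl algebra generated by $\fe^0$. Choose bases $(c_i)$ of $\fe_+$ and $(w_i)$ of $\fe^0_-$ with $[c_i,w_j]=\delta_{ij}z$.

For $x\in\fh$ let $q(x)\in A$ be the symmetrized quadratic element such that $[q(x),a]=[x,a]$ for all $a\in\fe^0$. The map $q$ is a homomorphism of Lie algebras. The formulas
\begin{equation}\label{eq:tensor}
x\mapsto x\otimes1+1\otimes q(x)\quad(x\in\fh),\qquad a\mapsto1\otimes a\quad(a\in\fe^0)
\end{equation}
define an isomorphism $U\cong U'\otimes A$, whose inverse sends $x\otimes1$ to $x-q(x)$.

If $k\in\fh_+$ and $[k,w_j]=\sum_is_{ij}w_i$, then $q(k)=\frac12\sum_{i,j}s_{ij}(w_ic_j+c_jw_i)$. Hence
\[
q(k)\equiv\tfrac12\tr_{\fe^0_-}(k)=\delta(k)-\delta'(k)\mod A\fe_+ .
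\]
It follows that \eqref{eq:tensor} induces an isomorphism
\[
M\cong M'\otimes A/A\fe_+=M'\otimes\widetilde F[w],
\]
under which $c_i$ acts as $\partial/\partial w_i$. An element $u\in D\subset M$ is annihilated by all $c_i$. So it has the form $r(u)\otimes1$, with $r(u)\in D'$. As an endomorphism of $M$ it equals $r(u)\otimes\mathrm{id}$. Therefore $r$ is a homomorphism of algebras.

\begin{proof}[Proof of \eqref{eq:red} in the Heisenberg case]
The Lie algebra $\bar\fg$ is the semidirect product of $\bar\fh$ and the abelian ideal $\bar\fe$. These two summands are orthogonal with respect to $B_f$. Let $\Lambda_1$ be the projection of $\Lambda$ to $\bar\fh$, and let $\Lambda_2=\Lambda\cap\bar\fe$. Then $\Lambda_1$ is closed under the bracket and preserves $\Lambda_2$. Hence $\Lambda_0=\Lambda_1\oplus a\Lambda_2$ is a Lie lattice for every $a\in E^\times$.

Choose $a$ so large that $\Lambda\subset\Lambda_0$ and that, in a basis of $a\Lambda_2$ in which $B_f$ is diagonal, all indices are large. This is possible because $B_f$ is non-degenerate on $\bar\fe$. (If the absolute value is trivial, $a=1$ will do.) Apply Lemma \ref{lem:bal} to $\Lambda_0$, using a basis compatible with the direct sum. We obtain an integral pair $(f,\Lambda_0^\flat)$ with
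\[
\Lambda_0^\flat=\Lambda'\oplus\Lambda'',\qquad \Lambda'\subset\bar\fh,\quad\Lambda''\subset\bar\fe,
\]
and $\|P\|_{f,\Lambda_0^\flat}\le\|P\|_{f,\Lambda_0}\le\|P\|_{f,\Lambda}$.

By construction, $\Lambda''$ is spanned by the images of a pair of dual bases $(c_i)$, $(w_i)$. Since $\Lambda'$ preserves $\Lambda''$, the elements $q(x_f)$ with $x\in\Lambda'$ have coefficients in $V$ with respect to these bases. Now \eqref{eq:tensor} shows that
\[
M_{f,\Lambda_0^\flat}\subset M'_{f',\Lambda'}\otimes_VV[w].
\]
If $\|P\|_{f,\Lambda}=1$, then $\beta(P)=r(\beta(P))\otimes1$ lies in the left hand side. Hence $r(\beta(P))\in M'_{f',\Lambda'}$, and \eqref{eq:red} follows from Lemma \ref{lem:PBW}.
\end{proof}

This completes the proof of Proposition \ref{prop:red}.

\section{Invariant operators on symmetric spaces}\label{s:main}

\subsection{Absence of poles}

\begin{thm}\label{thm:estimate}
To every twisted pair over a field $F$ one can assign a homomorphism of unital $F$-algebras $\gamma\colon D\to F[X]$ so that the following holds.
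\begin{enumerate}
\item The assignment is compatible with isomorphisms of twisted pairs and with extension of scalars.
\item If $F$ is a valued field, then
\[
\|\gamma(\beta(P))\|_{f,\Lambda}\le\|P\|_{f,\Lambda}
\]
for every Lie lattice $\Lambda$, every $f\in X$ and every $P\in F[X]^{\fk}$.
\end{enumerate}
\end{thm}
\begin{proof}
We argue by induction on $\dim\fg$, for all fields simultaneously. If $\bar\fg$ is semisimple, we take the map of \ref{ss:HC}, and (2) is Proposition \ref{prop:ss}.

Otherwise let $\widetilde F=F(X)$, the tautological point $f$, and $\fg'$, $f'$, $r$ be as in Section \ref{s:red}. By induction we have a homomorphism $\gamma'\colon D'\to\widetilde F[X']$. We set
\[
\gamma(u)=\gamma'(r(u))(f')\in\widetilde F.
\]
This is a homomorphism from $D$ to the field of rational functions on $X$, and it satisfies (1).

Let $E\supset\widetilde F$ be a valued field and let $\Lambda\subset\bar\fg\otimes E$ be a Lie lattice. The inductive hypothesis over $E$ and Proposition \ref{prop:red} give
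\begin{equation}\label{eq:key}
|\gamma(\beta(P))|\le\|\gamma'(r(\beta(P)))\|_{f',\Lambda'}\le\|\beta'^{-1}(r(\beta(P)))\|_{f',\Lambda'}\le\|P\|_{f,\Lambda}
\end{equation}
for $P\in F[X]^{\fk}$. We apply this inequality twice, with $E$ an algebraic closure of $\widetilde F$.

First let $h\in F[X]$ be an irreducible polynomial. Equip $E$ with an extension of the $h$-adic absolute value, and take $\Lambda=\bar\fg\otimes_FV$. The Taylor coefficients of $P$ at the tautological point lie in $F[X]\subset V$, so $\|P\|_{f,\Lambda}\le1$. By \eqref{eq:key}, the rational function $\gamma(\beta(P))$ has no pole along $h=0$. Since $h$ is arbitrary, $\gamma(\beta(P))\in F[X]$.

Now suppose that $F$ is a valued field, that $\Lambda_0\subset\bar\fg$ is a Lie lattice and that $f_0\in X(F)$. Equip $E$ with an extension of the absolute value $\|\cdot\|_{f_0,\Lambda_0}$, and let $\Lambda$ be the span of $\Lambda_0$ over the ring of integers $V$ of $E$. Then $(f-f_0)(\Lambda_-)\subset V$, so $\|P\|_{f,\Lambda}=\|P\|_{f_0,\Lambda_0}$. The left hand side of \eqref{eq:key} is $\|\gamma(\beta(P))\|_{f_0,\Lambda_0}$. This proves (2).
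\end{proof}

For the pair $\fg_0\oplus Fz$, statement (2) is Theorem \ref{thm:2}.

\subsection{The isomorphism}

\begin{thm}\label{thm:main}
For every twisted pair over a field $F$ of characteristic zero, $\gamma$ is an isomorphism of algebras
\[
\gamma\colon D\to F[X]^{\fk}.
\]
For every non-zero $P\in F[X]^{\fk}$, the polynomial $\gamma(\beta(P))-P$ has smaller degree than $P$.
\end{thm}
\begin{proof}
Let $P\in F[X]^{\fk}$ and $k\in\fk$. The automorphism $\exp(t\ad k)$ of the twisted pair $\fg\otimes F((t))$ fixes $P$. By Theorem \ref{thm:estimate}(1) it fixes $\gamma(\beta(P))$. Taking the coefficient of $t$, we see that $\gamma(\beta(P))$ is $\fk$-invariant.

Let $E$ be an algebraic closure of $F((t))$ with the $t$-adic absolute value, and let $\Lambda=\bar\fg\otimes_FV$. Fix $f_0\in X(F)$ and $\eta\in\bar\fp^*$, and put $f=f_0+t^{-1}\eta$. Let $m=\deg P$. The polynomial $P-P(f)\in E[X]$ is invariant. Its Taylor coefficients at $f$ are polynomials in $t^{-1}$ of degree less than $m$. Applying Theorem \ref{thm:estimate}(2) to it, and using $\gamma(\beta(1))=1$, we obtain
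\[
|\gamma(\beta(P))(f)-P(f)|\le\|P-P(f)\|_{f,\Lambda}\le|t|^{1-m}.
\]
Thus $\gamma(\beta(P))-P$ has degree less than $m$ on every line through $f_0$. Hence it has degree less than $m$.

It follows that $\gamma\circ\beta$ is a bijection of $F[X]^{\fk}$ onto itself. Since $\beta\colon F[X]^{\fk}\to D$ is bijective, so is $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Apply Theorem \ref{thm:main} to the twisted pair $\fg\oplus\mathbb{R}z$, where $\fg$ is the Lie algebra of $G$. The group $K$ acts by automorphisms of this pair. By Theorem \ref{thm:estimate}(1), $\gamma$ restricts to an isomorphism $D^K\to S(\fp)^K$.

The module $M$ is the space of continuous linear forms on jets of half-densities at the base point of $G/K$. Transposition identifies $\mathbb{D}(G/K)$ with the opposite of the commutative algebra $D^K$. Under this identification the principal symbol of $\beta(P)$ is the leading term of $P$. The last statement of Theorem \ref{thm:main} now shows that $\gamma$ induces the identity on the associated graded algebras.
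\end{proof}

\subsection{Locality}
Let $(\fg_0,\sigma)$ be an ordinary symmetric pair over $F$, and write $\fg_0=\fk\oplus\fp_0$. The algebra $S(\fp_0)^{\fk}$ is graded. By Theorem \ref{thm:main},
\[
\gamma\circ\beta=\mathrm{id}+\Theta_1+\Theta_2+\cdots,
\]
where $\Theta_j$ lowers the degree by $j$. The estimate implies that these operators are local.

\begin{cor}
If $P\in S(\fp_0)^{\fk}$ vanishes to order greater than $j$ at $f_0\in\fp_0^*$, then $(\Theta_jP)(f_0)=0$. Consequently $\Theta_j$ is a differential operator of order at most $j$ on the algebra $S(\fp_0)^{\fk}$.
\end{cor}
\begin{proof}
Take $E$ and $\Lambda$ as in the proof of Theorem \ref{thm:main}. Put $P_t(\xi)=P(t\xi)$ and $f=t^{-1}f_0$. Since $P_t(f+\eta)=P(f_0+t\eta)$, we have $\|P_t\|_{f,\Lambda}\le|t|^{j+1}$. On the other hand,
\[
\gamma(\beta(P_t))(f)=P(f_0)+\sum_{i\ge1}t^i(\Theta_iP)(f_0).
\]
The first claim follows from Theorem \ref{thm:estimate}(2).

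For the second claim, let $Q_0,\dots,Q_j$ and $P$ be invariant polynomials. The iterated commutator of $\Theta_j$ with $Q_0,\dots,Q_j$, applied to $P$ and evaluated at $f_0$, equals $\Theta_j\bigl(P\prod_i(Q_i-Q_i(f_0))\bigr)(f_0)$. This vanishes by the first claim.
\end{proof}

\begin{remark}
The proof does not use the commutativity theorem of \cite{L,D2}, and so reproves it. We expect that $\gamma$ coincides with the homomorphism of \cite{T}, but we have not compared the normalizations, and nothing above depends on this. For homogeneous spaces which are not symmetric, Duflo's conjecture \cite{D3} compares the center of the algebra of invariant operators with the Poisson center of the algebra of invariant symbols. We make no claim about that case.
\end{remark}

\end{document}
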